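\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\M}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1.}\enspace}

\begin{document}
\begin{center}
{\LARGE\bfseries Waring's problem for polynomial maps\par}
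\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip\noindent\textbf{Abstract.}\enspace
We count the representations of an integer vector as a sum of $s$ values of a system of
forms of degree at most $d$. Let $t$ be the least number of summands for which the
homogeneous equations of each degree cut out a complete intersection. The Hardy--Littlewood
asymptotic formula fails for $s<t$, and we prove it with a power saving for $s>d2^dt$.
The number of summands is thus determined up to a factor that depends only on the degree,
whatever the numbers of equations and variables. The proof bounds the number of integer zeros
of an arbitrary multilinear map by the dimension of a variety of chains of zeros.
The same bound shows that, for $g\ge3$, the equation $[X_1,Y_1]+\dots+[X_g,Y_g]=0$ has
\[
 c_{k,g}H^{2(g-1)k^2+2}+O\big(H^{2(g-1)k^2+2-\eta}\big)
\]
solutions in $k\times k$ integer matrices with entries at most $H$ in absolute value,
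where $c_{k,g}>0$ and $\eta>0$.

\medskip\noindent\textbf{Keywords}\quad Waring's problem $\cdot$ Circle method $\cdot$
Multilinear equations $\cdot$ Commutators

\smallskip\noindent\textbf{Mathematics Subject Classification (2020)}\quad
11P05 $\cdot$ 11P55 $\cdot$ 11D45 $\cdot$ 17B20

\section{Introduction}\label{sec:intro}
Let $F=(F_1,\dots,F_R)$ be a system of linearly independent integer forms in $n$ variables,
of degrees $1\le d_i\le d$, and put $K=d_1+\dots+d_R$. Write
\[
 F^{*s}(x_1,\dots,x_s)=F(x_1)+\dots+F(x_s).
\]
Fix a compact convex set $B\subset\R^n$ with nonempty interior. Waring's problem for $F$
asks for the size of
\[
 N_s(\nu;H)=\#\{x\in(\Z^n\cap HB)^s:F^{*s}(x)=\nu\}\qquad(\nu\in\Z^R).
\]
About $H^{sn}$ tuples are distributed among $O(H^K)$ values, so one expects $H^{sn-K}$
times a product of local densities. To write this product down, put $e(u)=e^{2\pi iu}$ and
\[
 S_q(a)=q^{-n}\sum_{x\bmod q}e(a\cdot F(x)/q),\qquad I(\beta)=\int_Be(\beta\cdot F(x))\,dx .
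\]
The singular series and the singular integral are
\[
 \mathfrak S(\nu)=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\(a,q)=1}}S_q(a)^se(-a\cdot\nu/q),
 \qquad
 \mathfrak J(\mu)=\int_{\R^R}I(\beta)^se(-\beta\cdot\mu)\,d\beta .
\]
For $v\in\R^R$ we write $v_H=(v_iH^{-d_i})_i$. The norm $|\cdot|$ is the maximum norm.
Implied constants may depend on $F$, $B$, $s$ and $\eps$.

The expectation is wrong when the equations have too many complex solutions. Let $F^{(j)}$
consist of the $R_j$ forms of degree $j$. Define $t(F)$ to be the least $t\ge1$ such that,
for each $j$ that occurs, the complex zero set of $(F^{(j)})^{*t}$ has codimension $R_j$.
We check in Section~\ref{sec:least} that $t(F)$ is finite. Up to a factor depending on
$d$, this is the only obstruction.

\begin{theorem}\label{th:main}
Put $t=t(F)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $s>d2^dt$, or that all the forms have degree $d\ge2$ and $s>d2^{d-1}t$.
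Then $\mathfrak S$ and $\mathfrak J$ converge absolutely, and there is an $\eta>0$ such that
\begin{equation}\label{eq:main}
 N_s(\nu;H)=\mathfrak S(\nu)\,\mathfrak J(\nu_H)\,H^{sn-K}+O(H^{sn-K-\eta})
\end{equation}
uniformly for $H\ge1$ and $\nu\in\Z^R$. The coefficient is positive if $F^{*s}=\nu$ has a
nonsingular solution over every $\Z_p$ and $F^{*s}=\nu_H$ has a nonsingular solution in the
interior of $B^s$.
\item If $s<t$, then $\max_\nu N_s(\nu;H)\gg H^{sn-K+1}$ along a sequence $H\to\infty$.
\end{enumerate}
\end{theorem}

No smoothness is assumed, and the span of the $F_i$ may contain forms in a single variable.
The simplest case is $t=1$.

\begin{corollary}\label{cor:regular}
If $F_1,\dots,F_R$ is a regular sequence in $\Q[x_1,\dots,x_n]$, then \eqref{eq:main} holds
for $s>d2^d$. For a regular sequence of quadratic forms it holds for $s\ge5$.
\end{corollary}

The number five is best possible already for $F=x^2$. For maps defined by a fixed formula on
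an algebra, $t$ stays bounded as the dimension of the algebra grows.

\begin{corollary}\label{cor:words}
Let $\mathcal A$ be an absolutely simple Lie algebra, or a central simple associative algebra,
over $\Q$, and let $\Lambda$ be a full lattice closed under its product. Let $w_1,\dots,w_k$
be homogeneous Lie polynomials, respectively noncommutative polynomials, with integer
coefficients and distinct degrees in $[1,d]$. Suppose that the values of each $w_i$ span
$\mathcal A$. Then \eqref{eq:main} holds for the system $(w_1,\dots,w_k)$, with variables in
$\Lambda$, whenever $s>10^6d^42^d$.
\end{corollary}

This includes the Hilbert--Kamke system $X_1^j+\dots+X_s^j=\nu_j$ $(1\le j\le d)$ in matrices
of any size. For the Lie bracket we can do much better than the general threshold.

\begin{theorem}\label{th:comm}
Let $\Lambda$ be a full lattice in a nonabelian reductive Lie algebra $\g$ over $\Q$. Put
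$m=\dim\g$ and $R=\dim[\g,\g]$. Let $F(x,y)=[x,y]$, written in bases of $\Lambda$ and
$[\Lambda,\Lambda]$, and suppose that the origin is interior to $B\subset\g_\R^2$.
Then \eqref{eq:main} holds for every $s\ge3$, and $\mathfrak S(0)\mathfrak J(0)>0$.
Uniformly in $\nu$, one also has
\begin{equation}\label{eq:small}
 N_2(\nu;H)\ll H^{4m-2R+\eps},\qquad N_1(\nu;H)\ll H^{2m-R+\eps}.
\end{equation}
\end{theorem}

Taking $\Lambda=M_k(\Z)$ gives the formula in the abstract. Both exponents in
\eqref{eq:small} are attained at $\nu=0$ by the solutions in which every $y_i$ is central.
For $s=2$ this proper linear subspace already has as many points, in order of magnitude, as
the main term of \eqref{eq:main}.

Siegel~\cite{Siegel} extended the circle method to sums of $d$th powers in a number field.
His number of summands grew with the degree of the field, and he asked whether this dependence
could be removed. Birch~\cite{Birch61} proved the asymptotic formula with $2^d+1$ summands in
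every field. The later history, and recent bounds for solubility, are given by
Davidson~\cite{Davidson}. In a basis of the ring of integers the $d$th power map is a regular
sequence of forms, and Theorem~\ref{th:main} answers the analogue of Siegel's question for
every system of forms.

The general theorems on systems of forms require each nonzero linear combination to have rank
at least of the order of $R$, where rank means the codimension of the singular locus. Birch's
theorem~\cite{Birch62} needs rank greater than $(d-1)2^{d-1}R(R+1)$.
Dietmann~\cite{Dietmann} and Schindler~\cite{Schindler} showed that rational combinations
suffice, and Browning and Heath-Brown~\cite{BHB} treated differing degrees. For quadratic forms
Rydin Myerson~\cite{RM} reduced the requirement to rank greater than $8R$. Kim and
Yeon~\cite{KY} have now reached $4R+1$ variables for smooth intersections of $R$ quadrics.
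Passing from $F$ to $F^{*s}$ multiplies each rank by $s$. If one combination has small rank,
these theorems therefore need $s$ to grow with $R$. For example, the map $X\mapsto X^2$ on
$k\times k$ matrices has $R=k^2$, while its off-diagonal entries have rank $2k-2$.
Arala, Getz, Hou, Hsu, Li and Wang~\cite{AGHHLW} treated signed sums of nine quaternion
squares. They left division algebras of degree $k\ge3$ open, and tentatively suggested that
their method might reach $s>4k$.

Glazer and Hendel~\cite{GH} obtained dimension-free results for the singularities of sums of
word maps and for the associated congruences. Their flatness theorem is the input to
Corollary~\ref{cor:words}. In degree two, the decoupling theorem of Guo, Oh, Zhang and
Zorin-Kranich~\cite{GOZZ} gives another way to bound the mean values below, in terms of linear
algebra attached to the system. We do not use it, and we know of no earlier bound independent of
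$R$ for a general system of degree three or more. A single commutator was studied by Browning,
Sawin and Wang~\cite{BSW}. Luo, Song and Zeng~\cite{LSZ} found the asymptotic formula for
$N_1(0;H)$, which is more precise than the last bound in \eqref{eq:small} at $\nu=0$. The proof
of Theorem~\ref{th:comm} uses their determination of the dimensions of the bracket fibres.

\head{Outline of the proof}
Weyl differencing reduces the problem to counting the integer zeros $(x_1,\dots,x_d)$ of a
multilinear map $\Phi$. With $x_2,\dots,x_d$ fixed, the possible $x_1$ form a lattice. We
replace $x_1$ by a vector $x_{d+1}$ of this lattice in a smaller box, do the same to $x_2$, and
continue cyclically until every vector is zero. Any $d$ consecutive terms of the resulting
sequence form a zero of $\Phi$. If $W_L$ is the variety of such chains of length $L$, a weighted
count shows that $\Phi$ has
\[
 O\big(H^{(\dim W_{d\ell})/\ell}\big)
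\]
zeros of height at most $H$, for each fixed $\ell$. Degenerate zeros enter only through this
dimension. We bound it by counting points modulo $p$. The equations of a chain fall into $d$
classes, within each of which no two equations share a variable, and this accounts for the
factor $d$ in our threshold.

Shrinking one block of variables at a time is a device of Davenport and Birch~\cite{Birch62}.
Chains are an integer substitute for the weighted degenerations that Glazer and
Hendel~\cite{GH} apply to jets and Hase-Liu~\cite{HL} applies over function fields. Isolating
frequencies and then taking a geometric mean is also a step in Mishra's work~\cite{Mishra},
which extends that of Browning and Yamagishi on rational surfaces.

Section~\ref{sec:least} proves the lower bound and the corollaries. Section~\ref{sec:circle}
deduces the theorems from two mean value estimates. These are proved in
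Section~\ref{sec:lattice}, using the dimension bounds of Section~\ref{sec:geom}.
Section~\ref{sec:remarks} discusses the threshold.

\section{The least number of summands}\label{sec:least}
We use two standard facts. First, an affine variety given by integer equations and having complex
dimension $\delta$ has $O(p^\delta)$ points over $\F_p$. It has $\gg p^\delta$ points for
infinitely many $p$, by the Lang--Weil estimate~\cite{LW} and Chebotarev's theorem. Second,
imposing $u$ homogeneous equations on a cone lowers its dimension by at most $u$.

\subsection{The geometric obstruction}
Let $p$ be large and let $a\in\F_p^{R_j}$ be nonzero. There is an $h$ with
$a\cdot F^{(j)}(h)\ne0$. Weil's bound on the lines of direction $h$ shows that the mean of
$e(a\cdot F^{(j)}(x)/p)$ is $O(p^{-1/2})$. By orthogonality the zeros of $(F^{(j)})^{*2R}$ have
density $O(p^{-R_j})$ modulo $p$. Hence $t(F)\le2R$. The codimension condition persists when a
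summand is added, as one sees by setting the new variables equal to zero and using the second fact.

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
For some $j$ the zero set of $(F^{(j)})^{*s}$ has codimension less than $R_j$. Imposing the other
$R-R_j$ equations, we find that the zero set of $F^{*s}$ has dimension at least $sn-R+1$. It thus
has $\gg p^{sn-R+1}$ points modulo infinitely many primes $p$. Choose $H\asymp p$ so that $HB$
contains a complete system of residues. The values of $F^{*s}$ on $(HB)^s$ include only
$O(p^{K-R})$ vectors in $p\Z^R$. One of them has $\gg p^{sn-K+1}$ representations.
\end{proof}

\subsection{Regular sequences and words}
\begin{proof}[Proof of Corollary~\ref{cor:regular}]
Any subset of a regular sequence of forms defines a variety of the expected codimension. Thus
$t(F)=1$, and Theorem~\ref{th:main}(i) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:words}]
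Glazer and Hendel~\cite[Theorems A and B]{GH} prove the following in characteristic zero.
Let $w$ have degree at most $d$, and suppose that it is either a Lie word that does not vanish on a
given simple Lie algebra, or an associative word that is generating on a given matrix algebra.
Then $w^{*u}$ is flat for $u\ge10^6d^3$. For a homogeneous word, being generating means that its
values span. Apply this to each $w_i$ on $\mathcal A\otimes\C$. The fibres of a flat map have the
expected codimension, so $t(F)\le10^6d^3$.
\end{proof}

\section{From a mean value to the asymptotic formula}\label{sec:circle}
For $\alpha\in\R^R$ put
\[
 S(\alpha)=\sum_{x\in\Z^n\cap HB}e(\alpha\cdot F(x)),\qquad\text{so that}\qquad
 N_s(\nu;H)=\int_{[0,1]^R}S(\alpha)^se(-\alpha\cdot\nu)\,d\alpha .
\]
Both theorems rest on an estimate of the shape
\begin{equation}\label{eq:mean}
 \int_{[0,1]^R}|S(\alpha)|^{s_0}\,d\alpha\ll H^{s_0n-K+\eps}\qquad(H\ge1,\ \eps>0).
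\end{equation}

\begin{proposition}\label{pr:mean}
Let $t\ge t(F)$. Put $s_1=2$ and $s_j=j2^{j-1}t$ for $j\ge2$. Then \eqref{eq:mean} holds with
$s_0=\sum_js_j$, the sum being over the distinct degrees that occur in $F$.
\end{proposition}

\begin{proposition}\label{pr:energy}
For the bracket in Theorem~\ref{th:comm}, \eqref{eq:mean} holds with $s_0=2$.
\end{proposition}

We prove these in Section~\ref{sec:lattice}. The passage to an asymptotic formula follows the usual
lines of the circle method. It needs only some power saving on the minor arcs, however small.
We take this from the multidimensional Weyl inequality of Stein and Wainger~\cite{SW}, in the form
given in~\cite[Theorem A.1]{MSZ}. Let $P=\sum_\gamma\xi_\gamma x^\gamma$ be a real polynomial of
degree at most $d$ in $n$ variables, and let $\Omega$ be a convex subset of the ball of radius
$X\ge2$ about the origin. Suppose that $|\xi_\gamma-a/q|\le q^{-2}$ with $(a,q)=1$, for some
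monomial $x^\gamma$ of degree $j\ge1$. Then
\begin{equation}\label{eq:weyl}
 \sum_{x\in\Z^n\cap\Omega}e(P(x))\ll_{n,d}X^n(\log X)\min(q,X^j/q)^{-c},
\end{equation}
where $c=c(n,d)>0$.

\begin{lemma}\label{le:circle}
If \eqref{eq:mean} holds for some $s_0\ge1$, then all the conclusions of
Theorem~\ref{th:main}(i) hold for every integer $s>s_0$.
\end{lemma}
\begin{proof}
We may take $H$ large. Put $Q=H^{1/(2R+4)}$. Consider triples $(q,a,\beta)$ with $a$ a vector
modulo $q$, $(a,q)=1$ and $\beta\in\R^R$. Call $\max(q,|\beta|)$ the level of the triple, and put
$V(q,a,\beta)=S_q(a)I(\beta)$. Distinct triples of level at most $2Q$ give distinct points
$a/q+\beta_H$ modulo $\Z^R$. Splitting the sum into residue classes modulo $q$ and comparing each
part with an integral gives, for these triples,
\begin{equation}\label{eq:major}
 H^{-n}S(a/q+\beta_H)=V(q,a,\beta)+O(Q^2/H).
\end{equation}
Let $\M$ be the set of points given by the triples of level at most $Q$.

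\head{Minor arcs}
We claim that there is a $\sigma>0$ such that
\begin{equation}\label{eq:minor}
 S(\alpha)\ll H^{n-\sigma}\qquad(\alpha\notin\M).
\end{equation}
By linear independence we can choose $R$ monomials, the $i$th of degree $d_i$, whose coefficients
$\xi_i$ in $\alpha\cdot F$ determine $\alpha$. The integer matrix taking $\alpha$ to $(\xi_i)$ is
nonsingular, and it is block diagonal according to degree. Put $Q_0=Q^{1/(2R)}$. Dirichlet's
theorem gives coprime $a_i,q_i$ with $q_i\le H^{d_i}/Q_0$ and $|q_i\xi_i-a_i|\le Q_0H^{-d_i}$.
If some $q_i$ exceeds $Q_0$, then \eqref{eq:weyl} gives \eqref{eq:minor}. Otherwise, inverting the
matrix gives $\alpha=a/q+\beta_H$ with $q\ll Q_0^R=Q^{1/2}$ and $|\beta|\ll Q_0$, so $\alpha\in\M$.
This proves the claim. By \eqref{eq:mean} and \eqref{eq:minor}, the complement of $\M$ contributes
$O(H^{sn-K-(s-s_0)\sigma+\eps})$ to $N_s(\nu;H)$.

\head{Major arcs}
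Give the set of triples counting measure in $(q,a)$ and Lebesgue measure in $\beta$. The triples of
level at most $Q$ have measure $O(Q^{2R+1})$. By \eqref{eq:major} the contribution of $\M$ is
\begin{equation}\label{eq:trunc}
 H^{sn-K}\Big(\int_{\text{level}\le Q}V^s\,e(-a\cdot\nu/q-\beta\cdot\nu_H)+O(Q^{-1})\Big).
\end{equation}
The same calculation for $|S|^{s_0}$, together with \eqref{eq:mean}, gives
\begin{equation}\label{eq:local}
 \int_{\text{level}\le Q}|V|^{s_0}\ll Q^\eps .
\end{equation}
A triple of level exactly $2Q$ gives a point outside $\M$. For such a triple, \eqref{eq:major} and
\eqref{eq:minor} show that $V\ll Q^{-\sigma'}$ with a fixed $\sigma'>0$. Neither this bound nor
\eqref{eq:local} involves $H$, so both hold for all large $Q$. Summing over dyadic ranges of the
level, we obtain
\[
 \int_{\text{level}>Q}|V|^s\ll Q^{-(s-s_0)\sigma'+\eps}.
\]
Hence $\mathfrak S$ and $\mathfrak J$ converge absolutely, and \eqref{eq:trunc} gives \eqref{eq:main}.

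Finally, $\mathfrak S(\nu)$ is the absolutely convergent product of the $p$-adic densities of
$F^{*s}=\nu$. By Hensel's lemma each is positive when there is a nonsingular solution. By Fourier
inversion $\mathfrak J$ is the continuous density of the image of Lebesgue measure on $B^s$ under
$F^{*s}$. It is positive at the image of an interior point where the Jacobian has rank $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i), assuming Proposition~\ref{pr:mean}]
If all the degrees equal $d\ge2$, then $s_0=d2^{d-1}t$. In general
\[
 s_0\le2+t\sum_{j=2}^dj2^{j-1}=2+(d-1)2^dt\le d2^dt .
\]
Now apply Lemma~\ref{le:circle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:comm}, assuming Proposition~\ref{pr:energy}]
Here $n=2m$ and $K=2R$. Lemma~\ref{le:circle} gives \eqref{eq:main} for $s\ge3$. Both $N_2(\nu;H)$ and
$N_1(\nu;H)^2$ are at most $\int|S|^2$, which gives \eqref{eq:small}.

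Over $\C$, a regular semisimple element and the sum of the corresponding simple root vectors have
the centre as their common centralizer. This is an open condition, so some $x_1,x_2\in\Lambda$
satisfy it. Then $[x_1,\g]+[x_2,\g]=[\g,\g]$, by duality for the Killing form. Setting every other
variable equal to zero gives a nonsingular integer zero of $F^{*s}$. A small multiple of it is
interior to $B^s$. Thus $\mathfrak S(0)\mathfrak J(0)>0$.
\end{proof}

\section{Lattice estimates for multilinear equations}\label{sec:lattice}
Let $d\ge2$ and let $\Phi:\Z^{n_1}\times\dots\times\Z^{n_d}\to\Z^R$ be multilinear. Write $Z_\Phi(H)$
for the number of its integer zeros of norm at most $H$. Extend the sequence $n_j$ with period $d$.
For vectors $x_i\in\C^{n_i}$, let $\Phi[x_j,\dots,x_{j+d-1}]$ be the value of $\Phi$ when each $x_i$
is placed in the slot congruent to $i$ modulo $d$. For $L\ge d$ define the variety of chains
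\[
 W_L(\Phi)=\Big\{(x_1,\dots,x_L)\in\prod_{j\le L}\C^{n_j}:
 \Phi[x_j,\dots,x_{j+d-1}]=0\ \text{ for }1\le j\le L-d+1\Big\}.
\]

\begin{proposition}\label{pr:chain}
For each $\ell\ge1$ and all $H\ge1$,
\[
 Z_\Phi(H)\ll_{\Phi,\ell}H^{(\dim W_{d\ell}(\Phi))/\ell}.
\]
\end{proposition}

For $\ell=1$ this is the trivial bound by the dimension of the zero set. We shall let $\ell$ grow.
The next proposition gives the two dimension bounds that we need. Its proof occupies
Section~\ref{sec:geom}. Note that if $\Psi$ is multilinear, then so is the sum $\Psi^{*k}$ of $k$
copies in disjoint variables.

\begin{proposition}\label{pr:geom}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\Psi$ be $d$-linear with values in $\Z^R$, and suppose that the zero set of $\Psi^{*t}$ has
codimension $R$. If $k\ge dt$, then $W_L(\Psi^{*k})$ has codimension $(L-d+1)R$.
\item Let $\s$ be a complex simple Lie algebra of dimension $m$, and let
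$\Phi((x_1,x_2),(y_1,y_2))=[x_1,y_1]+[x_2,y_2]$. Then $\dim W_L(\Phi)\le(L+1)m$.
\end{enumerate}
\end{proposition}

In case (i), put $\Phi=\Psi^{*k}$ and $n_\Phi=n_1+\dots+n_d$. Then
$(\dim W_{d\ell})/\ell=n_\Phi-dR+(d-1)R/\ell$. Taking $\ell$ large in Proposition~\ref{pr:chain} gives
\begin{equation}\label{eq:expected}
 Z_\Phi(H)\ll H^{n_\Phi-dR+\eps}.
\end{equation}

\subsection{Shrinking a box in a lattice}
Dividing the radius of a box by $M$ loses at most a factor $O(M^{\operatorname{rank}})$ in the number
of lattice points. For points on a subvariety the rank can be replaced by its dimension, provided
that we count all the lattice points in the smaller box.

\begin{lemma}\label{le:shrink}
Let $\Gamma$ be a subgroup of $\Z^m$. Let $Y\subset\C^m$ be a closed set of dimension $\delta\ge0$,
defined by polynomials of degree at most $D$. For $X>0$ and $M\ge1$,
\[
 \#\{x\in\Gamma\cap Y:|x|\le X\}\ll_{m,D}M^\delta\,\#\{x\in\Gamma:|x|\le X/M\}.
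\]
\end{lemma}
\begin{proof}
Let $A_1,\dots,A_r$ be nonempty finite sets of complex numbers, and let $Y'\subset\C^r$ be irreducible.
We first show that
\begin{equation}\label{eq:grid}
 \#\Big(Y'\cap\prod_iA_i\Big)\le\deg Y'\cdot\max_I\prod_{i\in I}\#A_i ,
\end{equation}
where $I$ runs over the sets of at most $\dim Y'$ coordinates that are nonconstant on $Y'$. This is
clear for a point. Otherwise choose a nonconstant coordinate $u_i$ and cut by the $\#A_i$ hyperplanes
on which it takes a value in $A_i$. The components of each section have smaller dimension and total
degree at most $\deg Y'$, and $u_i$ is constant on them. Induction gives \eqref{eq:grid}.

Take a Minkowski-reduced basis $v_1,\dots,v_r$ of $\Gamma$. It satisfies
$|\sum u_iv_i|\asymp_m\sum|u_i||v_i|$ for real $u_i$. Put $b_i=1+X/(M|v_i|)$. The number of points of
$\Gamma$ of norm at most $X/M$ is $\gg_m\prod_ib_i$. The points of norm at most $X$ have
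$|u_i|\ll_mX/|v_i|$, so each $u_i$ lies in a set $A_i$ of size $O_m(Mb_i)$. In the coordinates $u$, the
set $Y$ pulls back to a set of dimension at most $\delta$, whose components have total degree
$O_{m,D}(1)$ by B\'ezout's theorem. Since every $b_i\ge1$, \eqref{eq:grid} bounds the left side by
$O(M^\delta\prod_ib_i)$.
\end{proof}

\subsection{The weighted count of chains}
\begin{proof}[Proof of Proposition~\ref{pr:chain}]
Put
\[
 L=d\ell,\qquad M=(2H)^{1/\ell},\qquad H_j=HM^{-\lfloor(j-1)/d\rfloor}\quad(j\ge1).
\]
Thus $H_j=H$ for $j\le d$, $H_{j+d}=H_j/M$ for all $j$, and $H_j\le\frac12$ for $j>L$. A \emph{tail from
$i$} is a sequence of integer vectors $(x_j)_{j\ge i}$ such that
\[
 |x_j|\le H_j,\qquad\Phi[x_j,\dots,x_{j+d-1}]=0\qquad(j\ge i).
\]
Its terms with $j>L$ are zero. For $j\ge i$ put
\[
 \Gamma_j=\{u\in\Z^{n_j}:\Phi[u,x_{j+1},\dots,x_{j+d-1}]=0\},\qquad
 \mu_j=\#\{u\in\Gamma_j:|u|\le H_{j+d}\}.
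\]
These depend only on $x_{j+1},\dots,x_{j+d-1}$. We have $\mu_j\ge1$, with equality for $j>L-d$. Give the
tail the weight $\prod_{j\ge i}\mu_j^{-1}$.

A tail from $1$ begins with a zero counted by $Z_\Phi(H)$. Once $x_1,\dots,x_{j+d-1}$ are chosen, the
conditions on $x_{j+d}$ are that $x_{j+d}\in\Gamma_j$ and $|x_{j+d}|\le H_{j+d}$, because $x_{j+d}$
occupies the same slot as $x_j$. There are exactly $\mu_j$ choices. Hence
\begin{equation}\label{eq:weight}
 \text{the tails from $1$ have total weight }Z_\Phi(H).
\end{equation}

We now sum in the other order, removing the earliest term first. We claim that, for $1\le i\le L+1$ and
any nonempty closed set $W\subset\prod_{j=i}^L\C^{n_j}$, the tails from $i$ with $(x_i,\dots,x_L)\in W$
have total weight $O_W(M^{\dim W})$. For $i=L+1$ there is one tail, of weight one. Let $i\le L$ and assume
the claim for $i+1$. For $y=(x_{i+1},\dots,x_L)$ write $W_y=\{u:(u,y)\in W\}$. These closed sets are
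defined by polynomials of degree $O_W(1)$. For $0\le\delta\le n_i$ let $Y_\delta$ be the closure of the
constructible set on which $\dim W_y=\delta$. By the theorem on fibre dimensions, a nonempty $Y_\delta$
satisfies
\[
 \dim Y_\delta\le\dim W-\delta .
\]
Fix a tail from $i+1$ for which $\dim W_y=\delta$. It determines $\Gamma_i$ and $\mu_i$. Its extensions
to a tail from $i$ lying in $W$ are the points $x_i\in\Gamma_i\cap W_y$ with $|x_i|\le H_i$. By
Lemma~\ref{le:shrink} there are $O_W(M^\delta\mu_i)$ of them. Their total weight is therefore
$O_W(M^\delta)$ times the weight of the fixed tail. The claim for the sets $Y_\delta$ now bounds the
whole sum by
\[
 O_W\Big(\sum_\delta M^{\delta+\dim Y_\delta}\Big)=O_W(M^{\dim W}).
\]
This completes the induction. Every tail from $1$ has $(x_1,\dots,x_L)\in W_L(\Phi)$, so
\eqref{eq:weight} gives $Z_\Phi(H)\ll M^{\dim W_L(\Phi)}$.
\end{proof}

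\subsection{The mean values}
\begin{proof}[Proof of Proposition~\ref{pr:mean}]
We use induction on the number of distinct degrees, and let $d$ be the largest. If $d=1$, the integral
counts the solutions of $R$ independent linear equations in $2n$ variables, and the result is immediate.
Suppose that $d\ge2$. Let $F'$ consist of the forms of degree less than $d$, and put $s'=s_0-s_d$, an
even integer. Let $J$ count the solutions of
\begin{equation}\label{eq:lower}
 \sum_{i\le s'/2}\big(F'(y_i)-F'(y_i')\big)=0\qquad(y_i,y_i'\in\Z^n\cap HB),
\end{equation}
with $J=1$ if $F'$ is empty. By orthogonality and induction,
\begin{equation}\label{eq:J}
 J\ll H^{s'n-(K-dR_d)+\eps}.
\end{equation}
Orthogonality also shows that there are at most $J$ solutions if the right side of \eqref{eq:lower} is
replaced by any other vector.

Write $\Delta_hP(x)=P(x+h)-P(x)$, and let
$\Psi(h_1,\dots,h_d)=\Delta_{h_1}\cdots\Delta_{h_d}F^{(d)}$. This map is multilinear, and
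$\Psi(x,\dots,x)=d!\,F^{(d)}(x)$. The zero set of $\Psi^{*t}$ is a cone in $(\C^{tn})^d$. Its intersection
with the diagonal is cut out by $(d-1)tn$ linear equations and has dimension $tn-R_d$. The zero set of
$\Psi^{*t}$ therefore has codimension at least $R_d$, and so exactly $R_d$. Put $k=dt$ and
$\Phi=\Psi^{*k}$. Then \eqref{eq:expected} gives
\begin{equation}\label{eq:Z}
 Z_\Phi(H)\ll H^{dkn-dR_d+\eps}.
\end{equation}

Put $G=F^{*k}$ and $\mathcal X=(\Z^n\cap HB)^k$, so that
$S(\alpha)^k=\sum_{x\in\mathcal X}e(\alpha\cdot G(x))$. Squaring $d-1$ times and using Cauchy's inequality
in the usual way gives
\begin{equation}\label{eq:diff}
 |S(\alpha)|^{k2^{d-1}}\ll H^{(2^{d-1}-d)kn}\sum_{|h|\ll H}\ \sum_{x\in\mathcal X_h}
 e\big(\alpha\cdot\Delta_{h_2}\cdots\Delta_{h_d}G(x)\big).
\end{equation}
Here $h=(h_2,\dots,h_d)$, and $\mathcal X_h$ is the set of $x$ such that
$x+\sum_{i\in I}h_i\in\mathcal X$ for every $I\subset\{2,\dots,d\}$. The double sum is a sum of squares of
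absolute values, so it is real and nonnegative. After differencing, the components of degree $d$ are
$\Phi(x,h_2,\dots,h_d)$ plus a function of $h$. The other components depend only on $h$.

Multiply \eqref{eq:diff} by $|S(\alpha)|^{s'}$ and integrate. The double sum gives the number of solutions
of a system in $(h,x,y,y')$. Fix $h$. The equations of degree less than $d$ are \eqref{eq:lower} with a
prescribed right side, so they leave at most $J$ choices of $(y,y')$. For each choice, the equations of
degree $d$ prescribe $\Phi(x,h)$. Subtracting one solution from the others shows that the number of $x$ is
at most the number of $u$ with $|u|\ll H$ and $\Phi(u,h)=0$. Summing over $h$, we obtain
\[
 \int_{[0,1]^R}|S(\alpha)|^{s_0}\,d\alpha\ll H^{(2^{d-1}-d)kn}\,J\,Z_\Phi(CH)
\]
for a constant $C$. Since $k2^{d-1}=s_d$, the result follows from \eqref{eq:J} and \eqref{eq:Z}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:energy}]
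The integral counts solutions of $[x_1,y_1]=[x_2,y_2]$. Changing the sign of $y_2$ shows that it is at most
$Z_\Phi(CH)$, where $\Phi=[x_1,y_1]+[x_2,y_2]$ and $C$ is a constant. Over $\C$, the algebra $\g$ is the sum
of its centre $\z$ and simple ideals. Accordingly $W_L(\Phi)$ is the product of $\z^{2L}$ and the varieties
of chains in these ideals. Proposition~\ref{pr:geom}(ii) gives
\[
 \dim W_{2\ell}(\Phi)\le4\ell(m-R)+(2\ell+1)R .
\]
By Proposition~\ref{pr:chain}, $Z_\Phi(H)\ll H^{4m-2R+R/\ell}$ for each $\ell$.
\end{proof}

\section{Geometry of chains}\label{sec:geom}
It remains to prove Proposition~\ref{pr:geom}. In both parts we bound the number of points of $W_L$ modulo
a large prime $p$, with constants independent of $p$. We write $e_p(u)=e(u/p)$.

\subsection{Sums of a multilinear map}
\begin{proof}[Proof of Proposition~\ref{pr:geom}(i)]
Put $\Phi=\Psi^{*k}$. For $a\in\F_p^R$, let $b(a)$ be the mean of $e_p(a\cdot\Phi)$, and define $b_\Psi(a)$
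similarly. Averaging over any one slot shows that $b(a)$ is the probability that the linear form
$a\cdot\Phi$ in that slot vanishes identically, the other arguments being uniformly distributed. This is the
bias of $a\cdot\Phi$; see~\cite{Lovett} for its basic properties. In particular $0\le b_\Psi\le1$. Since
$b=b_\Psi^k$ and $k\ge dt$,
\begin{equation}\label{eq:bias}
 \sum_ab(a)^{1/d}\le\sum_ab_\Psi(a)^t=p^R\,\Pr(\Psi^{*t}=0)\ll1 .
\end{equation}

Put $L'=L-d+1$. The density of $W_L(\F_p)$ in its ambient space is
$p^{-L'R}\sum_{a_1,\dots,a_{L'}}T(a_1,\dots,a_{L'})$, where $T$ is the mean over $x_1,\dots,x_L$ of
\[
 e_p\Big(\sum_{j\le L'}a_j\cdot\Phi[x_j,\dots,x_{j+d-1}]\Big).
\]
Fix a residue class modulo $d$, and let $I$ be the set of $j\le L'$ in this class. We claim that
\begin{equation}\label{eq:class}
 |T|\le\prod_{j\in I}b(a_j).
\end{equation}
Each term of the phase contains exactly one vector whose index is in the class. The phase is therefore affine
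in the vectors $x_j$ with $j\in I$. Let $\lambda_j$ be the linear form that it applies to $x_j$. This depends
only on the vectors with index outside the class, and averaging over the $x_j$ gives
\[
 |T|\le\Pr(\lambda_j=0\text{ for all }j\in I).
\]
The terms containing $x_j$ have indices between $j-d+1$ and $j$. Only the last of them contains $x_{j+d-1}$.
Thus
\[
 \lambda_j=a_j\cdot\Phi[\,\cdot\,,x_{j+1},\dots,x_{j+d-1}]+\lambda_j',
\]
where $\lambda_j'$ involves only vectors of index at most $j+d-2$. Condition on the vectors of index less
than $j$. This determines $\lambda_i$ for all $i\in I$ with $i<j$. For fixed $x_{j+1},\dots,x_{j+d-2}$, the
condition $\lambda_j=0$ is an inhomogeneous linear system in $x_{j+d-1}$. It has no more solutions than the
homogeneous system obtained by deleting $\lambda_j'$. Averaging over $x_{j+1},\dots,x_{j+d-2}$ shows that the
conditional probability of $\lambda_j=0$ is at most $b(a_j)$. Multiplying over $j\in I$ proves \eqref{eq:class}.

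The geometric mean of \eqref{eq:class} over the $d$ classes gives $|T|\le\prod_{j\le L'}b(a_j)^{1/d}$. By
\eqref{eq:bias} the density of $W_L(\F_p)$ is $O(p^{-L'R})$. Hence $W_L$ has codimension at least $L'R$. It
is a cone defined by $L'R$ equations, so equality holds.
\end{proof}

\subsection{Sums of two brackets}
Let $\s$ have dimension $m$ and rank $r$, so that $m\ge3r$. Luo, Song and
Zeng~\cite[Proposition 4.1]{LSZ} prove that the fibre of the bracket $\s^2\to\s$ over $z$ has dimension $m$
for $z\ne0$ and dimension $m+r$ for $z=0$. In type $A$ the first assertion is due to Browning, Sawin and
Wang~\cite[Theorem 1.2]{BSW}. As in those papers, the fibre dimensions will control the nonzero Fourier
frequencies.

Choose a Chevalley basis, and let $\s_p$ be the reduction modulo a large prime. The Killing form $\kappa$ is
nondegenerate on $\s_p$. Fibre dimension is a constructible function, so the bounds above persist for all
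large $p$. The fibres have bounded degree. Hence $f(z)=\#\{(a,u)\in\s_p^2:[a,u]=z\}$ satisfies
\begin{equation}\label{eq:fibre}
 f(0)\ll p^{m+r},\qquad f(z)\ll p^m\quad(z\ne0),
\end{equation}
uniformly in $z$. Let $\s_p^a$ be the centralizer of $a$ and let $c(a)$ be its dimension. We have
$[a,\s_p]=(\s_p^a)^\perp$. Also $c(a)\ge r$, since the minors of $\operatorname{ad}a$ of size $m-r+1$ vanish
identically over $\Z$.

For $g=1,2$ let $T_g$ be the real symmetric matrix indexed by $\s_p^g$ whose $(X,Y)$ entry is one if
$\sum_{i\le g}[x_i,y_i]=0$, and zero otherwise. We use the Euclidean norm on functions on $\s_p^g$ and the
corresponding operator norm. Let $\Pi$ be the orthogonal projection onto the constant functions, and put
$T_g^\circ=(1-\Pi)T_g(1-\Pi)$.

\begin{lemma}\label{le:nonzero}
We have $\|T_1^\circ\|\ll p^{(m-r)/2}$ and $\|T_2^\circ\|\ll p^m$.
\end{lemma}
\begin{proof}
By orthogonality and invariance of $\kappa$,
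\[
 T_g=p^{-m}\sum_{a\in\s_p}U_a,\qquad U_a(X,Y)=e_p\Big(\sum_i\kappa([a,x_i],y_i)\Big).
\]
The matrix $U_a$ is Hermitian. Summing over the middle variable gives $U_a^2=p^{g(m+c(a))}P_a$, where $P_a$
is the orthogonal projection onto the functions invariant under translation by $(\s_p^a)^g$. As Hermitian
forms, therefore,
\[
 \pm T_g\le D,\qquad\text{where}\quad D=p^{-m}\sum_ap^{g(m+c(a))/2}P_a .
\]
The character $X\mapsto e_p(\sum_i\kappa(z_i,x_i))$ is fixed by $P_a$ if every $z_i$ lies in $[a,\s_p]$, and is
annihilated otherwise. So $D$ is diagonal in the basis of characters. A nontrivial character has some $z_i=z\ne0$,
and its eigenvalue is at most
\[
 p^{gm/2-m}\sum_{a:\,z\in[a,\s_p]}p^{gc(a)/2}.
\]
Now $\sum_{a:\,z\in[a,\s_p]}p^{c(a)}=f(z)\ll p^m$. For $g=2$ this gives the bound $O(p^m)$. For $g=1$ use
$p^{c(a)/2}\le p^{c(a)-r/2}$ to obtain $O(p^{(m-r)/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:geom}(ii)]
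We must restore the constant function $\one$. The difference $T_g-T_g^\circ=\Pi T_g+(1-\Pi)T_g\Pi$ has rank
at most two, and
\begin{equation}\label{eq:constant}
 \|T_g-T_g^\circ\|\le2\|T_g\one\|/\|\one\| .
\end{equation}
For $g=1$ we have $(T_1\one)(a)=p^{c(a)}$. The Fourier transform of $f$ at $a$ is $p^{m+c(a)}$. Parseval's
identity and \eqref{eq:fibre} give
\[
 \|T_1\one\|^2=\sum_ap^{2c(a)}=p^{-m}\sum_zf(z)^2\ll p^{m+2r}+p^{2m}\ll p^{2m}.
\]
Hence $\|T_1-T_1^\circ\|\ll p^{m/2}$, and $\Tr\big((T_1-T_1^\circ)^4\big)\ll p^{2m}$ since the rank is at most
two. On the other hand $\Tr(T_1^2)=f(0)$, so Lemma~\ref{le:nonzero} gives
\[
 \Tr\big((T_1^\circ)^4\big)\le\|T_1^\circ\|^2\,\Tr(T_1^2)\ll p^{m-r}p^{m+r}=p^{2m}.
\]
The triangle inequality for the Schatten $4$-norm now yields $\Tr(T_1^4)\ll p^{2m}$.

For $X=(x_1,x_2)$, the image of $Y\mapsto[x_1,y_1]+[x_2,y_2]$ is $(\s_p^{x_1}\cap\s_p^{x_2})^\perp$. Counting
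the kernel gives
\[
 (T_2\one)(X)=p^m\,\#(\s_p^{x_1}\cap\s_p^{x_2})=p^m\,T_1^2(x_1,x_2).
\]
Thus $\|T_2\one\|^2=p^{2m}\Tr(T_1^4)\ll p^{4m}$, while $\|\one\|^2=p^{2m}$. By \eqref{eq:constant} and
Lemma~\ref{le:nonzero}, $\|T_2\|\ll p^m$. Since $\Phi(X,Y)=-\Phi(Y,X)$, a chain is a walk in the graph with
adjacency matrix $T_2$. Therefore
\[
 \#W_L(\F_p)=\langle T_2^{L-1}\one,\one\rangle\le\|T_2\|^{L-1}p^{2m}\ll p^{(L+1)m},
\]
and $\dim W_L\le(L+1)m$.
\end{proof}

\section{Remarks on the threshold}\label{sec:remarks}
In degree two the bound $s\ge4t+1$ cannot be lowered for all $F$. For $F=x^2$ we have $t=1$. By Jacobi's
formula an odd positive integer $\nu$ has $8\sum_{q\mid\nu}q$ representations as a sum of four squares. This
is not $O(\nu)$, so the conclusions of Theorem~\ref{th:main}(i) fail for $s=4$.

The two factors in $d2^{d-1}$ have different sources. The factor $d$ comes from the classes of equations in a
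chain, and it cannot be avoided. Take $F=x_1\cdots x_d$ and $B=[-1,1]^d$, so that $t=1$. Setting the first
variable of each summand equal to zero gives $N_s(0;H)\gg H^{s(d-1)}$, which exceeds the expected order
$H^{sd-d}$ when $s<d$. The factor $2^{d-1}$ comes from differencing, and it disappears when $F$ is itself
$d$-linear. In that case put $u=\lceil dt/2\rceil$. Signs can be absorbed into one slot, so
\[
 \int_{[0,1]^R}|S(\alpha)|^{2u}\,d\alpha\le Z_{F^{*2u}}(CH)\ll H^{2un-dR+\eps}
\]
by \eqref{eq:expected}. Lemma~\ref{le:circle} then proves \eqref{eq:main} for $s\ge dt+2$. For multilinear
maps the factor $d$ is thus sharp up to two summands.

Two questions are not settled here. We do not know whether the factor $2^{d-1}$ can be replaced by a
polynomial in $d$ for every system. Nor do we obtain an asymptotic formula for two commutators, where the
linear subspaces of solutions must be taken into account. Finally, although the number of summands in
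Theorem~\ref{th:main} depends only on $d$ and $t$, the saving $\eta$ given by our proof depends on $n$ and $R$
as well.

\end{document}
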